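\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=22truemm]{geometry}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calK}{\mathcal{K}}
\DeclareMathOperator{\PrePer}{PrePer}
\DeclareMathOperator{\PGL}{PGL}

\begin{document}

\title[Uniform boundedness after a cyclic base change]{Uniform boundedness of rational preperiodic points after a cyclic base change}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove new unconditional cases of the uniform boundedness conjecture over a fixed number field. For any non-isotrivial family $f_t$ of monic polynomials over the affine line, there is an integer $m$ such that the rational periods of $f_{t^m}$ are uniformly bounded, apart from periods $2^k$ and $3\cdot 2^k$. Under a generic condition on the critical points, the number of all rational preperiodic points of $f_{t^m}$ is uniformly bounded. Explicit cases include $z^2-t^8$, $z^3+t^2$, and families of non-polynomial maps of every degree. We also prove Poonen's conjecture for $z^2+c$ when the denominator of $4c$ is an eighth power, and we bound the number of quadratic preperiodic points of $z^d+c$ for $d\geq 6$.
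\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

Let $K$ be a number field and $S$ a finite set of finite places of $K$. For a rational map $f\in K(z)$ of degree $d\geq 2$, write $f^{\circ n}$ for its $n$-th iterate and $\PrePer(f,K)$ for the set of points of $\bbP^1(K)$ with finite forward orbit. Morton and Silverman \cite{MS94} conjectured that $\#\PrePer(f,K)$ is bounded in terms of $d$ and $[K:\Q]$. For $z^2+c$ over $\Q$, the conjecture of \cite{FPS97,Poo98}, known as Poonen's conjecture, predicts that no rational cycle is longer than $3$.

A preperiodic point is an iterated preimage of a periodic point, so one has to control both preimages and cycles. Rational iterated preimages under $z^2+c$ were studied in \cite{FHIJMTZ09,FHS11}, and Sano \cite{San25} found the largest possible number of rational iterated preimages of $0$ under $z^d+c$ over $\Q$ for each $d$. Since then, the problem on preimages has been solved for all one-parameter families, and the problem on cycles for most unicritical families.

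\begin{thm}\label{thm:known}\leavevmode
\begin{enumerate}
\item \textup{\cite[Conjecture 1.1, Theorems 1.2 and 1.9]{JX26}} In a non-isotrivial one-parameter family of rational maps over $K$, the number of $K$-rational iterated preimages of a marked point is bounded independently of the $K$-rational parameter. Moreover, the gonality tends to infinity along any sequence of distinct geometric components of the curves $f_t^{\circ a}(z)=f_t^{\circ b}(z)$, $a>b\geq 0$.
\item \textup{\cite{Zha26}} If $d\geq 4$, or if $d=3$ and $\sqrt{-3}\notin K$, then $\#\PrePer(z^d+c,K)$ is bounded independently of $c\in K$.
\end{enumerate}
\end{thm}

Much less is known about cycles in other families. The bound of \cite{Ben07} grows with the number of places of bad reduction, and the uniform bounds of \cite{Loo21} assume conjectures of $abc$ type. In \cite{Ing15,Pas24}, uniform boundedness is proved for families in which a single place rules out long cycles.

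Our purpose is to bound cycles in arbitrary polynomial families. The map $z^d+c$ is conjugate to $c^{d-1}z^d+1$ for $c\neq0$, so Theorem~\ref{thm:known}(2) concerns a cyclic base change of the family $tz^d+1$. We show that such a base change has a similar effect on every family. Normalize each finite place $v$ by $v(K^\times)=\Z$, and let
\[
 \calD_m(K,S)=\{t\in K \mid v(t)\geq 0 \text{ or } m\mid v(t), \text{ for every finite } v\notin S\}
\]
be the set of parameters whose denominator is an $m$-th power outside $S$. For $f\in K[t][z]$, regard the roots of $\partial f/\partial z$ as Puiseux series in $1/t$. We say that such a critical point \emph{escapes} if the pole orders of its iterates are unbounded.

\begin{thm}\label{thm:main}
Let $f\in K[t][z]$ be non-isotrivial and monic of degree $d\geq 2$ in $z$. There are an integer $m\geq 1$, depending only on $f$, and a constant $B=B(f,K,S)$ such that the following hold for all $t\in\calD_m(K,S)$.
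\begin{enumerate}
\item The length of every $K$-rational cycle of $f_t$ is at most $B$, or is of the form $2^k$ or $3\cdot 2^k$.
\item If every critical point of $f$ of even local degree escapes, then $\#\PrePer(f_t,K)\leq B$.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:base change}
Let $P\in K[t]$ be a non-constant polynomial whose degree is divisible by $m$, for example $P=t^m$. Then the conclusions of Theorem~\ref{thm:main} hold for $f_{P(t)}$ for all $t\in K$, with a constant $B$ independent of $t$.
\end{cor}

In the basic examples the exponent is small, and many families need no base change.

\begin{thm}\label{thm:explicit}
Let $m\geq 4$ be even and $d\geq2$. In each of the following families, the number of $K$-rational preperiodic points is bounded independently of the parameter.
\begin{enumerate}
\item The maps $z^2+c$ with $c\in\calD_{2m}(K,S)$.
\item The maps $z^3+c$ with $c\in\calD_{2}(K,S)$.
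\item The maps $z^d+\sum_{i<d}a_i(t)z^i$ with $t\in K$, where the $a_i=b_it^m+(\text{lower terms})\in K[t]$ are general in the following sense: $b_{d-1}\neq0$, and $g\cdot(g+b_{d-1})$ is separable for $g=\sum_{i<d}b_iz^i$.
\item The maps $t^mA_1(z)/A_2(z)$ with $t\in K^\times$, where $A_1,A_2\in K[z]$ have degree $d$ and $zA_1A_2$ is separable.
\end{enumerate}
\end{thm}

For quadratic polynomials over $\Q$, the method gives the conjectured answer.

\begin{thm}\label{thm:Q}
Let $c\in\Q$, and suppose that the denominator of $4c$ is a perfect $k$-th power.
\begin{enumerate}
\item If $k\geq 8$ is divisible by $4$, then $z^2+c$ has no rational cycle longer than $2$, and $\#\PrePer(z^2+c,\Q)\leq 9$.
\item If $k\geq 3$ is odd, then the length of every rational cycle of $z^2+c$ is a power of $2$.
\end{enumerate}
\end{thm}

The bounds of \cite{Zha26} depend on the field, not only on its degree. Our last result treats all quadratic extensions of $K$ at once.

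\begin{thm}\label{thm:quadratic points}
For $d\geq 6$, the number of preperiodic points of $z^d+c$ of degree at most $2$ over $K$ is bounded independently of $c\in K$.
\end{thm}

We outline the strategy. A family $(x_i)_{i\in\Z/n\Z}$ of distinct points of $\bbP^1(K)$ is called \emph{$m$-balanced at $v$} if the $x_i$ have homogeneous coordinates $X_i\in K^2$ such that, for $i\neq j$, the class of $v(\det(X_i,X_j))$ modulo $m$ depends only on $\gcd(i-j,n)$. This property is invariant under $\PGL_2(K)$. Suitable cross-ratios of a balanced family lift to the curves $u^m+w^m=1$ or $u^m+w^2=1$ over a fixed number field, which leads to the following criterion.

\begin{thm}\label{thm:criterion}
For $m\geq 3$ there is a constant $B=B(K,S,m)$ with the following property. If $(x_i)_{i\in\Z/n\Z}$ is $m$-balanced at every finite $v\notin S$, then either $n\leq B$, or $m$ is odd and $n$ is of the form $2^k$ or $3\cdot 2^k$.
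\end{thm}

Cycles are always balanced at places of good reduction. At the other places, we control the distances within a cycle of an arbitrary polynomial by the escape rates of its critical points. In a family these rates are fixed rational multiples of $v(t)$, and Theorem~\ref{thm:main} follows.

\begin{rem}
The idea of passing from congruences between valuations to points on Fermat curves is due to Zhang \cite{Zha26}, as is the use of R\'emond's theorem in genus one. His argument works with the other preimages $\zeta x$ of $f(x)$, which for $z^d+c$ are defined over a fixed field. They are not available for a general map, so we use only the points of the cycle. The analysis at good places is that of the dynamical units in \cite{MS95}. The descent to $u^m+w^k=1$ follows \cite{DG95}. Theorem~\ref{thm:Q} uses the theorem of Darmon--Merel and the curves $y^2=x^3\pm1$, which are also the inputs for $d\geq3$ in \cite{San25}.
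\end{rem}

\begin{rem}
We do not prove uniform boundedness for $z^2+c$ with arbitrary $c$, and we cannot exclude the exceptional lengths in Theorem~\ref{thm:main}(1). On the other hand, our results allow any number of bad places, and no local obstruction is needed at them. For instance, $z^2-t^8$ has $\Q_p$-rational cycles of every length at each odd prime $p$ dividing the denominator of $t$.
\end{rem}

\subsection*{Organization of this paper}
Section~\ref{sec:prelim} collects the geometric and Diophantine tools. Section~\ref{sec:general} proves Theorem~\ref{thm:criterion}, Theorem~\ref{thm:main}, and Corollary~\ref{cor:base change}. Section~\ref{sec:explicit} proves Theorems~\ref{thm:explicit}, \ref{thm:Q}, and~\ref{thm:quadratic points}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Geometry}\label{subsec:geometry}

For a finite place $v$, let $F_v$ be a complete algebraically closed extension of $K_v$ with value group $\mathbb{R}$, and put $\log|x|=-v(x)$. We recall some standard facts on discs in $F_v$; see \cite[Chapter 3]{Ben19}.

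Let $h=\sum a_i(z-x)^i$ be a non-constant polynomial. It maps the closed (resp.\ open) disc $D$ of radius $r$ about $x$ onto the closed (resp.\ open) disc of radius $r'=\max_{i\geq1}|a_i|r^i$ about $h(x)$, and
\begin{equation}\label{eq:schwarz}
 |h(y)-h(y')|/r'\leq |y-y'|/r\qquad (y,y'\in D).
\end{equation}
The degree $e$ of $h$ on $D$ is the largest (resp.\ smallest) index attaining the maximum. If $|e|=1$, the Newton polygon of $h'$ shows that $D$ contains exactly $e-1$ critical points, counted with multiplicity. The preimage of a closed (resp.\ open) disc is a finite disjoint union of closed (resp.\ open) discs, each mapping onto it. These are the maximal discs in the preimage, and we call them its \emph{components}.

A cycle of length $n$ is always indexed by $\Z/n\Z$, with $f(x_i)=x_{i+1}$.

\begin{lem}\label{lem:ultrametric}\leavevmode
\begin{enumerate}
\item Let $\sigma$ be an ultrametric on $\Z/n\Z$ with $\sigma(i+1,j+1)\leq\sigma(i,j)$ for all $i,j$. Then $\sigma(i,j)$ depends only on $\gcd(i-j,n)$.
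\item If $f$ has good reduction at $v$, then its $K$-rational cycles are $m$-balanced at $v$ for all $m$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Applying the inequality $n$ times shows that $\sigma$ is translation invariant. Hence $\sigma(0,ka)\leq\sigma(0,a)$ for all $k\geq 1$, and $\sigma(0,a)$ depends only on the subgroup generated by $a$.

(2) Choose each $X_i$ of $v$-adic norm $1$. Then $|\det(X_i,X_j)|$ is the chordal distance, which $f$ does not increase \cite[Theorem 2.17]{Sil07}. Now apply (1).
\end{proof}

The next lemma passes from periodic to preperiodic points. The argument is that of \cite{DP20}.

\begin{lem}\label{lem:tails}
Let $f_t$ be a non-isotrivial family of rational maps of degree $d\geq 2$ parametrized by a curve $T$ over $K$, and let $N\geq1$. The number of points of $\PrePer(f_t,K)$ of eventual period at most $N$ is bounded independently of $t\in T(K)$.
\end{lem}

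\begin{proof}
Let $Z_k\subset T\times\bbP^1$ be the curve $f_t^{\circ(k+N!)}(z)=f_t^{\circ k}(z)$, so that $Z_{k-1}\subset Z_k$. By Theorem~\ref{thm:known}(1), there is $k\geq1$ such that all geometric components of $Z_k$ not contained in $Z_{k-1}$ have genus at least $2$. By Faltings's theorem \cite{Fal83}, the set $(Z_k\setminus Z_{k-1})(K)$ is finite.

If $t$ is not in the projection of this set, then every point to be counted lies in the fiber of $Z_{k-1}$, since otherwise one of its iterates would lie in $Z_k\setminus Z_{k-1}$. These fibers have bounded size. For each of the finitely many other $t$, the set $\PrePer(f_t,K)$ is finite by Northcott's theorem.
\end{proof}

\subsection{Arithmetic}\label{subsec:arithmetic}

We use the following special case of R\'emond's quantitative Mordell--Lang theorem.

\begin{thm}[\cite{Rem00}]\label{thm:remond}
Let $A$ be a polarized abelian variety over a number field $L$, and let $\Delta\geq1$. There is a constant $C$ such that $\#(Z\cap A(L))\leq C$ for every irreducible curve $Z\subset A_{\overline L}$ of degree at most $\Delta$ that is not a translate of an elliptic curve.
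\end{thm}

Define
\[
 \Lambda_{m,k}=\{\lambda\in K\setminus\{0,1\}\mid m\mid v(\lambda)\text{ and }k\mid v(1-\lambda)\text{ for every finite }v\notin S\}.
\]

\begin{prop}\label{prop:diophantine}
Suppose that $k=m\geq3$, or that $k=2$ and $m\geq4$ is even.
\begin{enumerate}
\item The set $\Lambda_{m,k}$ is finite unless $(m,k)=(3,3)$ or $(4,2)$.
\item There is a constant $C=C(K,S,m)$ such that
\[
 \#\{\lambda\in\Lambda_{m,k}\mid \phi(\lambda)\in\Lambda_{m,k}\}\leq C
\]
for every $\phi\in\PGL_2(K)$ that does not preserve the set $\{0,1,\infty\}$.
\end{enumerate}
\end{prop}

\begin{proof}
For each $r\geq 1$, only finitely many classes in $K^\times/(K^\times)^r$ have valuation divisible by $r$ at all finite $v\notin S$. This follows from the finiteness of the class group and the unit theorem. Hence one number field $L$ contains an $m$-th root of $\lambda$ and a $k$-th root of $1-\lambda$ for all $\lambda\in\Lambda_{m,k}$.

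Let $Y$ be the smooth projective model of $u^m+w^k=1$, and let $\pi=u^m\colon Y\to\bbP^1$. Then $\Lambda_{m,k}\subset\pi(Y(L))$. The map $\pi$ has degree $mk$ and is branched exactly over $0,1,\infty$, with indices $m,k,m$. Thus $2g(Y)-2=mk-2k-m$. Apart from the two listed cases we have $g(Y)\geq2$, and both assertions follow from Faltings's theorem.

In the two remaining cases, $Y$ is an elliptic curve with origin $(u,w)=(0,1)$. It suffices to bound the number of $L$-points on the curve
\[
 Z_\phi=\{(P,Q)\in Y\times Y\mid \pi(Q)=\phi(\pi(P))\}.
\]
Its two projections are finite of degree at most $mk$, so its degree is bounded independently of $\phi$. Suppose that a component is a translate of an elliptic curve. Both projections are \'etale on that component. The function $\pi(Q)=\phi(\pi(P))$ on it therefore has branch locus equal both to $\{0,1,\infty\}$ and to $\phi(\{0,1,\infty\})$, a contradiction. So Theorem~\ref{thm:remond} applies to each component.
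\end{proof}

\section{Proof of main results for arbitrary families}\label{sec:general}

\subsection{Reduction to generalized Fermat curves}\label{subsec:reduction}

Let $(x_i)_{i\in\Z/n\Z}$ be distinct points, and write $[i,j]=\det(X_i,X_j)$. For a triple $T=(a,b,c)$ of distinct indices, let $\lambda_T\in\PGL_2(K)$ send $x_a,x_b,x_c$ to $\infty,1,0$. By the Pl\"ucker relation,
\[
 \lambda_T(x_j)=-\frac{[a,b][c,j]}{[b,c][a,j]},\qquad
 1-\lambda_T(x_j)=\frac{[a,c][b,j]}{[b,c][a,j]}.
\]
Suppose that the family is $m$-balanced at $v$. Write $v([i,j])\equiv\delta(i-j)\pmod m$, where $\delta(i)$ depends only on $\gcd(i,n)$. For $T=(0,s,2s)$, $j\notin T$, and any $r$, the number $\lambda=\lambda_{T+r}(x_{j+r})$ satisfies
\begin{equation}\label{eq:valuations}
\begin{aligned}
 v(\lambda)&\equiv\delta(j-2s)-\delta(j) &&\pmod m,\\
 v(1-\lambda)&\equiv\delta(2s)-\delta(s)+\delta(j-s)-\delta(j) &&\pmod m.
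\end{aligned}
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
First suppose that $n$ is not of the form $2^k$ or $3\cdot2^k$. Then $n$ has a prime factor $p$ such that either $p\geq5$, or $p=3$ and $9\mid n$. Put $s=n/p$, $T=(0,s,2s)$, and
\[
 J=\{j\in\Z/n\Z\mid j,\ j-s,\ j-2s\text{ are units}\}.
\]
If $p^2\mid n$, then $\#J=\varphi(n)$. Otherwise $p\geq5$ and $\#J=\varphi(n)(p-3)/(p-1)$. In both cases $\#J\geq\varphi(n)/2$.

Since $\gcd(2s,n)=s$, the congruences \eqref{eq:valuations} give $\lambda_{T+r}(x_j)\in\Lambda_{m,m}$ for all $r$ and all $j\in J+r$. For all but at most three values of $r$, the sets underlying $T$ and $T+r$ differ, so $\lambda_{T+r}\circ\lambda_T^{-1}$ does not preserve $\{0,1,\infty\}$. For these $r$, Proposition~\ref{prop:diophantine} gives $\#(J\cap(J+r))\leq C$. Summing over $r$, we obtain
\[
 \varphi(n)^2/4\leq(\#J)^2=\sum_{r\in\Z/n\Z}\#(J\cap(J+r))\leq (C+3)n.
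\]
As $\varphi(n)^2/n\to\infty$, this bounds $n$.

It remains to treat $n=2^k$ and $n=3\cdot2^k$ when $m$ is even. In the latter case, the family $(x_{3i})_{i\in\Z/2^k\Z}$ is again $m$-balanced. So we may assume $n=2^k\geq8$. Take $s=1$ and $j\equiv3\pmod4$. Then \eqref{eq:valuations} reads
\[
 v(\lambda)\equiv0,\qquad v(1-\lambda)\equiv2(\delta(2)-\delta(1))\pmod m.
\]
Hence $\lambda_{(0,1,2)}(x_j)$ and $\lambda_{(4,5,6)}(x_j)$ both lie in $\Lambda_{m,2}$ for all $n/4$ of these indices $j$. Proposition~\ref{prop:diophantine} gives $n\leq4C$.
\end{proof}

\subsection{Cycles at a place of bad reduction}\label{subsec:bad}

In this subsection, $v$ has residue characteristic greater than $d$, and $f\in F_v[z]$ is any monic polynomial of degree $d$. Put
\[
 G(z)=\lim_{n\to\infty}d^{-n}\log\max\{1,|f^{\circ n}(z)|\},\qquad \calK=\{G=0\}.
\]
A critical point $\gamma$ \emph{escapes at $v$} if $G(\gamma)>0$. Let $M$ be the largest of the numbers $G(\gamma)$, let $H\subset\mathbb{R}$ be the group they generate, and set
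\[
 \Sigma=\{d^{-j}G(\gamma)\mid j\geq0,\ \gamma\text{ escapes at }v\}.
\]
We have $G\circ f=dG$, and $G(z)=\log|z|$ when $|z|$ is large. So for $s>0$ and large $n$, the sets $\{G\leq s\}$ and $\{G<s\}$ are the preimages under $f^{\circ n}$ of the closed and open discs of radius $\exp(d^ns)$ about $0$.

For $x\in\calK$, let $D_s(x)$ be the component of $\{G\leq s\}$ containing $x$, and let $\rho_x(s)$ be the logarithm of its radius. Then $f(D_s(x))=D_{ds}(f(x))$. The set $U(x)=\bigcap_{s>0}D_s(x)$ is a point or a closed disc. Any two such sets are equal or disjoint, and $f(U(x))\subset U(f(x))$.

The following lemma is a form of the known description of the tree of a polynomial \cite{DMc08,Tru14}. We include a proof of what we need.

\begin{lem}\label{lem:tree}
Let $x\in\calK$.
\begin{enumerate}
\item The function $\rho_x$ is continuous and strictly increasing, and $\rho_x(s)=s$ for $s\geq M$.
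\item Let $s<s'$ be consecutive elements of $\Sigma$, and let $n$ be least with $d^ns\geq M$. Then
\[
 \rho_x(s')-\rho_x(s)=\frac{d^ns'-d^ns}{e_0e_1\cdots e_{n-1}},
\]
where $e_i$ is the degree of $f$ on $f^{\circ i}(D_s(x))$.
\item If $y\in\calK\setminus U(x)$, then $\log|x-y|=\rho_x(s)$ for some $s\in\Sigma$.
\end{enumerate}
\end{lem}

\begin{proof}
Take $n$ large. The degree of $f^{\circ n}$ on a disc is a product of integers at most $d$, so it has absolute value $1$. Therefore the number of components of $\{G\leq s\}$ is $d^n$ minus the number of critical points of $f^{\circ n}$ in this set. The same holds for $\{G<s\}$. At the critical points of $f^{\circ n}$, the function $G$ takes values in $\Sigma\cup\{0\}$, so the two numbers agree when $s\notin\Sigma$. Every component of $\{G\leq s\}$ contains a component of $\{G<s\}$. For $s\notin\Sigma$, it thus contains exactly one. In the case of $D_s(x)$, this is the open disc about $x$ of the same radius.

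Let $a_i$ be the Taylor coefficients of $f^{\circ n}$ at $x$. Comparing radii gives
\[
 d^ns=\max_{i\geq1}\bigl(\log|a_i|+i\rho_x(s)\bigr),
\]
where one $n$ serves for all $s$ above any given positive number. So $\rho_x$ is continuous, strictly increasing, and piecewise affine. Its right slope at $s$ is $d^n$ divided by the degree of $f^{\circ n}$ on $D_s(x)$. Its left slope is given in the same way by the corresponding open disc. If $s\notin\Sigma$, the two discs contain the same zeros of $f^{\circ n}$, so the slopes agree.

For $s\geq M$, the set $\{G\leq s\}$ has one component, on which $f$ has degree $d$. Hence the slope is $1$ there. Since $\rho_x(s)=s$ for large $s$, we get (1). It also follows that the formula for the right slope holds as soon as $d^ns\geq M$, which gives (2).

In (3), continuity gives $s>0$ with $\rho_x(s)=\log|x-y|$. The point $y$ lies in $D_s(x)\cap\{G<s\}$, but not in the open disc about $x$ of the same radius. Therefore $s\in\Sigma$.
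\end{proof}

\begin{prop}\label{prop:local}
Let $q\geq0$ be an integer with $M\leq d^qG(\gamma)$ for every critical point $\gamma$ that escapes at $v$. Let $\ell$ be a prime. Assume that $\ell>d$, or that $\ell=2$ and all critical points of even local degree escape at $v$. Let $\Gamma\subset\mathbb{R}$ be the $\Z_{(\ell)}$-module generated by $\ell^{-(q+1)d}H$. Then, for every cycle $(x_i)_{i\in\Z/n\Z}$ in $F_v$, the class of $\log|x_i-x_j|$ modulo $\Gamma$ depends only on $\gcd(i-j,n)$ for $i\neq j$.
\end{prop}

\begin{proof}
\emph{Step 1: $\rho_x(s)\in\Gamma$ for all $x\in\calK$ and $s\in\Sigma$.}
We have $\rho_x(M)=M\in H$, and only finitely many elements of $\Sigma$ exceed a given one. So it suffices to show that the differences in Lemma~\ref{lem:tree}(2) lie in $\Gamma$. Each of the two terms in the numerator has the form $d^jG(\gamma)$ with $j\in\Z$ and is at least $M$. This forces $j\geq0$, so the numerator lies in $H$.

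If $\ell>d$, no $e_i$ is divisible by $\ell$. Suppose that $\ell=2$ and $e_i$ is even. Then $f^{\circ i}(D_s(x))$ contains an odd number of critical points, counted with multiplicity. Hence it contains a critical point $\gamma$ of even local degree, and
\[
 d^{-q}M\leq G(\gamma)\leq d^is<M.
\]
This holds for at most $q$ indices $i$. In both cases the exponent of $\ell$ in the denominator is at most $qd$, which proves the claim.

By Lemma~\ref{lem:tree}(3), it follows that
\begin{equation}\label{eq:distinct}
 \log|x_i-x_j|\in\Gamma\qquad\text{whenever }U(x_i)\neq U(x_j).
\end{equation}
If all $U(x_i)$ are points, we are done. Otherwise each $U(x_i)$ is a disc of radius $r_i>0$, since $f(U(x_i))\subset U(x_{i+1})$.

\emph{Step 2: $\log r_i\in\Gamma$.}
By symmetry take $i=0$. If $M=0$, then $r_0=1$ by Lemma~\ref{lem:tree}(1), so assume $M>0$. The equivalence relation $U(x_i)=U(x_j)$ is translation invariant. Hence it is congruence modulo a divisor $k$ of $n$.

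Let $c_i$ be the number of critical points in $U(x_i)$, counted with multiplicity. Then $\sum_{0\leq i<k}c_i\leq d-1$. For all small $s$, the map $f^{\circ k}$ sends $D_s(x_0)$ onto $D_{d^ks}(x_0)$ with degree
\[
 e=\prod_{0\leq i<k}(1+c_i)\leq2^{d-1}.
\]
If $a$ is the $e$-th Taylor coefficient of $f^{\circ k}$ at $x_0$, then $\rho_{x_0}(d^ks)=\log|a|+e\rho_{x_0}(s)$. Letting $s\to0$ gives $\log r_0=\log|a|+e\log r_0$. Therefore
\[
 (e-1)\log r_0=e\rho_{x_0}(s)-\rho_{x_0}(d^ks).
\]
Since $\rho_{x_0}$ is strictly increasing, $e\neq1$. Choose $s$ small with $s,d^ks\in\Sigma$. By the proof of Step~1, the right-hand side lies in $\ell^d\Gamma$. The exponent of $\ell$ in $e-1$ is at most $d$, so $\log r_0\in\Gamma$.

\emph{Step 3.}
Define $\sigma(i,j)=|x_i-x_j|/r_i$ if $U(x_i)=U(x_j)$, and $\sigma(i,j)=1$ otherwise. This is an ultrametric, and $\sigma(i+1,j+1)\leq\sigma(i,j)$ by \eqref{eq:schwarz}. By \eqref{eq:distinct} and Step~2, we have $\log|x_i-x_j|\equiv\log\sigma(i,j)$ modulo $\Gamma$. Lemma~\ref{lem:ultrametric}(1) finishes the proof.
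\end{proof}

\subsection{Escape rates in a family}\label{subsec:specialization}

Let $f\in K[t][z]$ be monic of degree $d$, and let $\gamma_1,\dots,\gamma_{d-1}$ be its critical points, listed with multiplicity. The next lemma is of the same kind as the local results of \cite{Ing13}.

\begin{lem}\label{lem:specialization}
There are an integer $N\geq1$ and rational numbers $\alpha_i\geq0$, depending only on $f$, with the following properties. We have $\alpha_i>0$ if and only if $\gamma_i$ escapes. If $v\nmid N$ and $t_0\in K$ satisfies $|t_0|>1$, then the $\gamma_i$ specialize to the critical points of $f_{t_0}$ in $F_v$, and the function $G$ of $f_{t_0}$ takes the value $\alpha_i\log|t_0|$ at the $i$-th of them.
\end{lem}

\begin{proof}
By the theorems of Puiseux and Eisenstein, there are integers $b,N\geq1$ and a number field $L$ such that, with $t=\tau^{-b}$, the $\gamma_i$ and the coefficients of $f$ lie in $R=\mathcal{O}_L[1/N][[\tau]][\tau^{-1}]$. Embed $L$ in $F_v$ over the field generated by the coefficients of $f$, and choose $\tau_0$ with $\tau_0^{-b}=t_0$. Evaluation at $\tau_0$ is a ring homomorphism $R\to F_v$. It carries the factorization $\partial f/\partial z=d\prod(z-\gamma_i)$ to that of $f_{t_0}'$.

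Let $A\geq0$ bound the pole orders in $\tau$ of the coefficients of $f$. If all iterates of $\gamma_i$ have pole order at most $A$, their values at $\tau_0$ are bounded by $|\tau_0|^{-A}$, and we put $\alpha_i=0$.

Otherwise some $f^{\circ n}(\gamma_i)$ has pole order $A'>A$, and $\gamma_i$ escapes. Enlarge $N$ so that the leading coefficient of this one series is a unit. Its value at $\tau_0$ then has absolute value $|\tau_0|^{-A'}$. For $|z|>|\tau_0|^{-A}$ we have $|f_{t_0}(z)|=|z|^d$, hence $G(z)=\log|z|$. So $\alpha_i=A'/(bd^n)$ has the required property.
\end{proof}

\subsection{Completion of proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If all critical points of even local degree escape, put $\ell=2$. Otherwise let $\ell$ be a prime greater than $d$. Take $N$ and $\alpha_i$ from Lemma~\ref{lem:specialization}. Let $Q$ be a common denominator of the $\alpha_i$, and choose $q\geq0$ with $\alpha_j\leq d^q\alpha_i$ for all $j$ and all $i$ with $\alpha_i>0$. Set
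\[
 m=Q\,\ell^{(q+1)d+2}.
\]
Enlarging $S$ enlarges $\calD_m(K,S)$, so we may assume that $S$ contains the places dividing $N\cdot d!$.

Let $t\in\calD_m(K,S)$, and let $(x_i)$ be a cycle of $f_t$ in $K$. We claim that it is $\ell^2$-balanced at every finite $v\notin S$. If $v(t)\geq0$, this is Lemma~\ref{lem:ultrametric}(2).

Suppose that $v(t)<0$. By Lemma~\ref{lem:specialization}, the map $f_t$ satisfies the hypotheses of Proposition~\ref{prop:local} with the above $q$ and $\ell$. Indeed, for $\ell=2$, every non-escaping $\gamma_i$ is a root of $\partial f/\partial z$ of even multiplicity, and this remains so when several of them merge. Since $m\mid v(t)$, we have $H\subset\ell^{(q+1)d+2}\Z$, and so $\Gamma\subset\ell^2\Z_{(\ell)}$. The valuations $v(x_i-x_j)$ are integers, and $\Gamma\cap\Z\subset\ell^2\Z$. The claim follows, with $X_i=(x_i,1)$.

Theorem~\ref{thm:criterion} now gives (1). For $\ell=2$ it bounds the lengths of all cycles, and Lemma~\ref{lem:tails} gives (2).
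\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:base change}]
Choose $S$ so that, outside $S$, the coefficients of $P$ are integral and its leading coefficient is a unit. For $v\notin S$, either $v(P(t))\geq0$ or $v(P(t))=v(t)\deg P$. Thus $P(K)\subset\calD_m(K,S)$.
\end{proof}

\section{Proof of main results for explicit families}\label{sec:explicit}

\subsection{Explicit exponents}

The distances for $z^d+c$ can be computed directly. Part (1) below is \cite[Section 2]{Zha26}. Part (2) includes the places above $2$, which we need over $\Q$.

\begin{lem}\label{lem:unicritical}
Let $f=z^d+c$ with $c\in K$.
\begin{enumerate}
\item Suppose that $v\nmid d$ and $R=|c|^{1/d}>1$. If $x\neq y$ in $F_v$ have bounded orbits, then $|x|=R$ and $|x-y|=R^{1-(d-1)j}$ for an integer $j\geq0$.
\item Let $d=2$, let $v$ be any finite place, and let $(x_i)_{i\in\Z/n\Z}$ be a cycle in $K$. If $v(4c)\geq0$, then $v(x_i-x_j)$ depends only on $\gcd(i-j,n)$. If $v(4c)<0$, then $v(4c)=-2e$ for an integer $e$, and $e\mid v(x_i-x_j)$ for all $i\neq j$.
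\end{enumerate}
\end{lem}

\begin{proof}
(1) If $|x|\neq R$, then $|f(x)|>R$ and the orbit is unbounded. If $|x-y|<R$, then $|f(x)-f(y)|=R^{d-1}|x-y|$. The distance is multiplied in this way until it equals $R$.

(2) Put $R=\max\{1,|4c|^{1/2}\}$. If $|2z|>R$, then $|f(z)|=|z|^2>|z|$, so $z$ is not periodic. Thus $|2x_i|\leq R$. If $|x_i-x_j|>R$, then $|x_i+x_j|=|x_i-x_j|$, and the distance would be squared at every step. Hence $|x_i\pm x_j|\leq R$.

If $R=1$, then $f$ does not increase distances in the cycle, and Lemma~\ref{lem:ultrametric}(1) applies. Let $R>1$. If $|2x_i|<R$, then $|2x_{i+1}|=|2c|>R$, which is impossible. So $|2x_i|=R$, and $e=\log R$ is an integer. Whenever $|x_i-x_j|<R$, we have $|x_i+x_j|=R$, and $f$ multiplies the distance by $R$. Thus every distance is an integral power of $R$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:explicit}]
All four families are non-isotrivial. For (3) and (4), note that as $t\to\infty$ in $\mathbb{C}$, a fixed point tends to a simple zero of $g$ or $A_1$, and its multiplier tends to infinity. By Theorem~\ref{thm:criterion} and Lemma~\ref{lem:tails}, it suffices to show that cycles of length at least $2$ are $m$-balanced outside a fixed finite set of places, where we take $m=4$ in (2). By Lemma~\ref{lem:ultrametric}(2), only the places of bad reduction matter.

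(1) For $v\notin S$ with $v\nmid2$, the integer $e$ in Lemma~\ref{lem:unicritical}(2) is divisible by $m$.

(2) Let $v\notin S$, $v\nmid3$, and $v(c)<0$. By Lemma~\ref{lem:unicritical}(1), we have $v(c)=-3e$ for an integer $e$, and $v(x_i-x_j)\in-e+2e\Z$. Since $e$ is even, all these valuations are congruent modulo $4$.

(3) Put $b=b_{d-1}$. After excluding finitely many places, we may assume that the $a_i$ have integral coefficients, and that $b$ and the discriminant of $g(g+b)$ are units. At a bad place we have $R=|t|^m>1$. Write
\[
 f_t(z)=(z+a)z^{d-1}+h(z),
\]
where $|a|=R$, and $h$ has degree at most $d-2$ and coefficients bounded by $R$. Points with $|z|>R$ have unbounded orbit. If $|z|>1$ and $|f_t(z)|\leq R$, then $|z+a|\leq R/|z|<R$, so $|z|=R$ and $|z+a|\leq1$. Thus bounded orbits stay in the union of
\[
 D=\{|z|\leq1\}\quad\text{and}\quad D'=\{|z+a|\leq1\}.
\]

The distance between these discs is $R$. The displayed expression for $f_t$ shows that it multiplies distances in $D'$ by $R^{d-1}$. The polynomial $t^{-m}f_t$ reduces to $g$. So a point $x\in D$ with $f_t(x)\in D\cup D'$ reduces to a simple root of $g$ or $g+b$, and $f_t$ multiplies distances in the residue class of $x$ by $R$. Consequently, the distance between two points of a cycle is multiplied by powers of $R$ until it equals $1$ or $R$. This gives $m\mid v(x_i-x_j)$.

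(4) After excluding finitely many places, we may assume that $A_1,A_2$ have integral coefficients and unit leading and constant coefficients, and that $A_1A_2$ has unit discriminant. The reduction is then good when $|t|=1$. Conjugation by $1/z$ gives a map of the same shape with $t$ replaced by $1/t$, so assume $R=|t|^m>1$.

The map sends the disc $\{|z|>1\}\cup\{\infty\}$ into itself and strictly contracts distances in the coordinate $1/z$. Hence a cycle of length at least $2$ avoids this disc. Its points satisfy $|A_1(x_i)|\leq1/R$, so they reduce to simple zeros of $A_1/A_2$. If $|x_i-x_j|<1$, the map therefore multiplies this distance by $R$. Again $m\mid v(x_i-x_j)$.
\end{proof}

\begin{rem}
The computation in (3) is also valid over the field of Puiseux series. There it shows that $\partial f/\partial z$ does not vanish at any point with bounded orbit. So all critical points of a general family escape, and in this sense the hypothesis of Theorem~\ref{thm:main}(2) is generic.
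\end{rem}

\subsection{Quadratic polynomials over $\Q$}

We need the following Diophantine results.

\begin{thm}\label{thm:fermat}\leavevmode
\begin{enumerate}
\item \textup{\cite{Wil95,TW95}} For $m\geq3$, the equation $X^m+Y^m=Z^m$ has no solution in non-zero integers.
\item \textup{\cite{DM97}} For $p\geq4$, every solution of $X^p+Y^p=Z^2$ in coprime integers has $XYZ\in\{0,\pm1\}$.
\item \textup{(Fermat)} The equations $X^4\pm Y^4=Z^2$ have no solution in non-zero integers.
\item \textup{(Classical; see \cite[Section 4]{San25})} The affine rational points of $y^2=x^3-1$ have $x=1$, and those of $y^2=x^3+1$ have $x\in\{-1,0,2\}$.
\end{enumerate}
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:Q}]
Put $m=k/2$ in case (1) and $m=k$ in case (2). Let $(x_i)_{i\in\Z/n\Z}$ be a cycle in $\Q$. By Lemma~\ref{lem:unicritical}(2), at every prime $v$ the class of $v(x_i-x_j)$ modulo $m$ depends only on $\gcd(i-j,n)$.

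Suppose that an odd prime $p$ divides $n$, and put $s=n/p$. In the identity
\[
 \frac{x_0-x_s}{x_0-x_{2s}}+\frac{x_s-x_{2s}}{x_0-x_{2s}}=1,
\]
both summands are non-zero $m$-th powers up to sign. This contradicts Theorem~\ref{thm:fermat}(1). Hence $n$ is a power of $2$, which proves (2).

Now let $m\geq4$ be even, and suppose that $4\mid n$. Apply \eqref{eq:valuations} with $s=n/4$ and $j=3s$. We get $\lambda=\pm u^m$ and $1-\lambda=\pm w^2$ with $u,w\in\Q^\times$, where the two signs are not both negative. Replacing $(u,w)$ by $(1/u,w/u^{m/2})$ if necessary, we obtain
\[
 w^2=u^m\pm1.
\]
If $4\mid m$, this contradicts Theorem~\ref{thm:fermat}(3). If $6\mid m$, it contradicts Theorem~\ref{thm:fermat}(4), since $u^{m/3}$ is a non-zero square and $w\neq0$. Otherwise $2p\mid m$ for a prime $p\geq5$. Writing $u^{m/p}=X/Y$ in lowest terms, with $X$ and $Y$ positive squares, gives $X^p+(\pm Y)^p=Z^2$ for a non-zero integer $Z$. Theorem~\ref{thm:fermat}(2) then forces $X=Y=Z^2=1$, which is not a solution.

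Therefore $n\leq2$. By \cite{Poo98}, a quadratic polynomial over $\Q$ with no rational cycle longer than $3$ has at most $9$ preperiodic points in $\bbP^1(\Q)$.
\end{proof}

\subsection{Quadratic points}

To avoid the class groups of the varying quadratic fields, we use a function of a periodic point and its conjugate that takes values in $K$.

\begin{proof}[Proof of Theorem~\ref{thm:quadratic points}]
We may enlarge $K$ so that it contains the group $\mu_d$ of $d$-th roots of unity. By Northcott's theorem we may assume $c\neq0$. Put $f=z^d+c$ and $m=d-1$. The periodic points in $K$ are bounded in number by Theorem~\ref{thm:known}(2).

Let $x$ be a periodic point of degree $2$ over $K$, and let $x'$ be its conjugate. Then $x'$ is periodic. Since $f$ is injective on periodic points, $x^d\neq x'^d$, and $f(x)$ also has degree $2$. Put $\xi=x/x'+x'/x\in K$. For $\zeta\in\mu_d\setminus\{1\}$, put
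\[
 A_\zeta=(x-\zeta x')(x-\zeta^{-1}x')=xx'\,(\xi-\zeta-\zeta^{-1})\in K^\times.
\]
We claim that, for $v\nmid d$, the class of $v(A_\zeta)$ modulo $m$ does not depend on $\zeta$. Embed $K(x)$ in $F_v$.

Suppose that $v(c)\geq0$. As in \cite[Section 2]{Zha26}, the quotients
\[
 \frac{f^{\circ(j+1)}(x)-f^{\circ(j+1)}(x')}{f^{\circ j}(x)-f^{\circ j}(x')}
\]
are integral, and their product over a period is $1$. So they are units. The quotient for $j=0$ is $\prod_{\zeta\neq1}(x-\zeta x')$, a product of integral factors. Hence $v(A_\zeta)=0$.

Suppose that $v(c)<0$, and put $e=-v(c)/d$. By Lemma~\ref{lem:unicritical}(1), we have $2e=-v(xx')\in\Z$ and $v(x-\zeta x')=-e+mej_\zeta$ with $j_\zeta\in\Z$. Therefore
\[
 v(A_\zeta)=-2e+me(j_\zeta+j_{\zeta^{-1}}).
\]
If $e\notin\Z$, then $v$ ramifies in $K(x)$, so its extension is invariant under conjugation. This gives $j_\zeta=j_{\zeta^{-1}}$. In either case $v(A_\zeta)\equiv-2e\pmod m$, and the claim is proved.

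Since $d\geq6$, there are three distinct numbers $a_1,a_2,a_3$ of the form $\zeta+\zeta^{-1}$ with $\zeta\in\mu_d\setminus\{1\}$. Let $\phi\in\PGL_2(K)$ send them to $0,1,\infty$. Then $\phi(\xi)$ and $1-\phi(\xi)$ are fixed multiples of $(\xi-a_1)/(\xi-a_3)$ and $(\xi-a_2)/(\xi-a_3)$. By the claim, $\phi(\xi)\in\Lambda_{m,m}$ for a set $S$ depending only on $K$ and $d$. By Proposition~\ref{prop:diophantine}(1), the ratio $x'/x$ thus lies in a finite set $W$ independent of $c$.

Put $\tau=x'/x$ and $\tau'=f(x')/f(x)$. Both lie in $W$, and $\tau'\neq1$. They satisfy
\[
 (\tau^d-\tau')x^d=(\tau'-1)c\neq0.
\]
So $f$ has at most $d(\#W)^2$ periodic points of degree $2$.

We have shown that periodic points of degree at most $2$ have period bounded by some $N$ independent of $c$. By \cite[Theorem 1.8]{DP20}, the number of preperiodic points of $z^d+c$ of eventual period at most $N$ in a number field containing $c$ is bounded in terms of $d$, $N$, and the degree of the field. Hence the forward orbits of all preperiodic points of degree at most $2$ have bounded size. These points are therefore roots of a single equation $f^{\circ a}(z)=f^{\circ b}(z)$, with $a>b$ independent of $c$.
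\end{proof}

\end{document}
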